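\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[A noncommutative return times theorem]{A noncommutative return times theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bourgain's return times theorem for positive Dunford--Schwartz operators on noncommutative $L_p$-spaces in the H\"older range of exponents, settling a problem raised by Hong and Sun. More generally, every bounded weight that is good for the classical pointwise ergodic theorem is good for the noncommutative one. The system that generates the weight may be noncommutative as well.
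\end{abstract}

\maketitle

\section{Introduction}

This paper concerns weighted individual ergodic theorems in noncommutative $L_p$-spaces. The unweighted theory is due to Lance \cite{La}, Yeadon \cite{Y} and Junge and Xu \cite{JX}. Our aim is to bring Bourgain's return times theorem into their setting.

We begin with some notation. A \emph{weight} is a complex sequence $a=(a_k)_{k\geq0}$. For $1\leq q<\infty$ we write $a\in W_q$ if
$$\|a\|_{W_q}=\sup_{n\geq1}\Big(\frac1n\sum_{k=0}^{n-1}|a_k|^q\Big)^{1/q}<\infty,$$
and we put $W_\infty=\ell_\infty$. A weight is \emph{classically good} if $\frac1n\sum_{k<n}a_k\,\varphi\circ\theta^k$ converges almost everywhere for every probability preserving system $(X,\nu,\theta)$ and every $\varphi\in L_\infty(X)$. The return times theorem \cite{B,BFKO} states that if $(Y,\mu,S)$ is an ergodic probability preserving system and $g\in L_\infty(Y)$, then $(g(S^k\eta))_k$ is classically good for almost every $\eta\in Y$. Its content is that the exceptional set does not depend on the second system.

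Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A \emph{positive Dunford--Schwartz operator} is a positive linear map $T$ on $L_1(\M)+\M$ that is contractive on $L_1(\M)$ and on $\M$. We consider
$$M_nx=\frac1n\sum_{k=0}^{n-1}T^kx\qquad\mbox{and}\qquad A^a_nx=\frac1n\sum_{k=0}^{n-1}a_kT^kx.$$
Almost everywhere convergence is replaced by almost uniform (a.u.) or bilateral almost uniform (b.a.u.) convergence; see Section 2.

Chilin, Litvinov and Skalski \cite{CLS} proved b.a.u.\ convergence for bounded Besicovitch weights, and Litvinov \cite{Li} obtained a Wiener--Wintner theorem. Hong and Sun \cite{HS} treated the larger class of Bellow and Losert, which they presented as a step towards a noncommutative return times theorem. Further weighted results are due to O'Brien \cite{O1,O2}. More recently, convergence has been obtained along independent random sequences \cite{LZ,CLZ}, the primes \cite{HW} and polynomials \cite{HLRW}. An orbit of a general ergodic system, however, is not almost periodic and has no independence or quantitative bound on its exponential sums. To our knowledge the return times problem has remained open, even for automorphisms and bounded $x$. The classical proof in \cite{BFKO} selects intervals along each orbit of the second system and arranges them in layers, and here the second system has no points.

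Let $1<q\leq\infty$ and let $q'$ be the conjugate index. We call a weight \emph{$q$-universal} if the following holds for every $(\M,\tau,T)$ as above: whenever $q'\leq p<\infty$ and $x\in L_p(\M)$, the sequence $(A_n^ax)_n$ converges b.a.u., and it converges a.u.\ if also $p\geq2$.

\begin{thm}\label{main}
Let $1<q\leq\infty$.
\begin{itemize}
\item[(i)] Let $(Y,\mu,S)$ be an ergodic probability preserving system and $g\in L_q(Y)$. Then $(g(S^k\eta))_k$ is $q$-universal for almost every $\eta\in Y$.

\item[(ii)] If $q\geq2$, a weight in $W_q$ is $q$-universal if and only if it is classically good.

\item[(iii)] Let $\cN$ be a von Neumann algebra with a normal faithful tracial state $\sigma$. Let $\beta:\cN\to\cN$ be a normal, unital, completely positive, trace preserving map whose only fixed points are the scalars. For $y\in L_q(\cN)$ and $\varepsilon>0$ there is a projection $f\in\cN$ with $\sigma(f^\perp)<\varepsilon$ such that all $f\beta^k(y)f$ are bounded and the weight
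$$\big(\omega(f\beta^k(y)f)\big)_{k\geq0}$$
is $q$-universal for every state $\omega$ of $f\cN f$, normal or not.
\end{itemize}
\end{thm}

\begin{remark}
Part (ii) applies to every bounded classically good weight, for instance to Rudolph's multiple term return times sequences \cite{R}. In (iii), the states of $f\cN f$ take the place of the points of a set of large measure. For bounded weights and operators on commutative spaces, results like (ii) and (iii) are due to \c{C}\"omez, Lin and Olsen \cite{CLO}.

Almost uniform convergence can fail for $p<2$ even when $a\equiv1$ \cite{HR}. We do not know whether (ii) holds for $1<q<2$. We also claim nothing for $1/p+1/q>1$, where classical results are known \cite{DLTT}.
\end{remark}

Part of our argument parallels the proof of the noncommutative Cotlar inequality by Hong, Lai, Ray and Xu \cite[Proposition 1.3]{HLRX}. They compose a singular integral with an average. This produces a scalar function that has no pointwise bound, but that the commutative theory controls in mean. An operator H\"older inequality then turns the mean bound into domination by $(M_\varepsilon f^s)^{1/s}$. Using the same H\"older inequality with $s=2$, we obtain the following Cotlar type inequality for oscillations.

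\begin{prop}\label{cotlar}
Let $a\in W_2$ be real and classically good, let $x\in L_2(\M)$ be selfadjoint, and let $\delta>0$. There is an integer $L$ such that for every $R\geq L$ some $w\in L_1(\M)_+$ with $\|w\|_1\leq\delta$ satisfies
\begin{equation}\label{cot}
(A_n^ax-A_{n'}^ax)^2\leq\delta+w+M_nw+M_{n'}w,\qquad L\leq n,n'\leq R.
\end{equation}
\end{prop}

In our case we compose a weighted average with the adjoint of a much longer one. The resulting scalar function is the correlation of $a$ with its shifts, and the classical hypothesis says that its oscillation is small in mean. Testing a weight on its own shifts is the idea behind the orthogonality criterion of \cite{BFKO}; see also \cite{LMM,Z}. We replace the layers of intervals by a separation argument and a weak limit. The H\"older step supplies one majorant for all the short scales at once, and a slowly varying operator cut-off makes it strong enough for one-sided convergence.

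\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces}
We refer to \cite{PX} for the spaces $L_p(\M)$ and the algebra $L_0(\M)$ of $\tau$-measurable operators. We write $L_p^{sa}$ for the selfadjoint part of $L_p(\M)$, and set $|x|^2=x^*x$ and $\re x=(x+x^*)/2$. We shall use
\begin{equation}\label{elem}
|x+y|^2\leq2|x|^2+2|y|^2\qquad\mbox{and}\qquad(\re x)^2\leq\tfrac12(x^*x+xx^*).
\end{equation}
The operator H\"older inequality (see \cite{M} and \cite[Lemma 2.4]{HLRX}) is needed in its quadratic form. For finite families $\xi_l\in\M$ and $\zeta_l\in L_0(\M)$,
\begin{equation}\label{holder}
\Big|\sum_l\xi_l\zeta_l\Big|^2\leq\Big\|\sum_l\xi_l\xi_l^*\Big\|_\infty\sum_l\zeta_l^*\zeta_l.
\end{equation}
This follows by writing the sum as a row times a column.

\subsection{Dunford--Schwartz operators}
From now on $T$ is a positive Dunford--Schwartz operator. It is contractive on every $L_p(\M)$, and its adjoint $T^*$ with respect to the trace is of the same kind. Kadison's inequality \cite{K} states that $(Tx)^2\leq T(x^2)$ for selfadjoint $x\in\M$. By continuity it holds on $L_p^{sa}$ for $p\geq2$.

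Yeadon's inequality \cite{Y} states that for $w\in L_1(\M)_+$ and $\lambda>0$ there is a projection $e\in\M$ with
\begin{equation}\label{yeadon}
\tau(e^\perp)\leq C\|w\|_1/\lambda\qquad\mbox{and}\qquad e(M_nw)e\leq\lambda\quad\mbox{for all }n\geq1.
\end{equation}
Here and below $C$ denotes an absolute constant. Note that $M_1w=w$.

\subsection{Almost uniform convergence}
\begin{definition}
A sequence $(x_n)$ in $L_0(\M)$ converges a.u.\ to $x$ if there are projections $e$ with $\tau(e^\perp)$ arbitrarily small and $\|(x_n-x)e\|_\infty\to0$. It converges b.a.u.\ if the same holds with $\|e(x_n-x)e\|_\infty$.
\end{definition}

The space $L_0(\M)$ is complete for both notions \cite[Section 2]{CLS}. By intersecting countably many projections, we see that $(x_n)$ converges a.u.\ as soon as for every $\varepsilon>0$ there is a projection $e$ with
\begin{equation}\label{cauchy}
\tau(e^\perp)\leq\varepsilon\qquad\mbox{and}\qquad\limsup_{n,n'\to\infty}\|(x_n-x_{n'})e\|_\infty\leq\varepsilon.
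\end{equation}
The same criterion with $e$ on both sides gives b.a.u.\ convergence.

\subsection{Some auxiliary lemmas}
The first lemma rests on a weighted maximal inequality of a known type (compare \cite{O1}).

\begin{lemma}\label{closed}
Let $1\leq p<\infty$. The set of $(a,x)\in W_{p'}\times L_p(\M)$ for which $(A^a_nx)_n$ converges b.a.u.\ is closed in each variable separately. For $p\geq2$ the same holds for a.u.\ convergence.
\end{lemma}

\begin{proof}
Let $x\geq0$, $a\geq0$, $\|a\|_{W_{p'}}\leq1$ and $\lambda>0$. For $p>1$, Young's inequality gives $a_kx\leq\lambda a_k^{p'}+\lambda^{1-p}x^p$. Hence
$$0\leq A_n^ax\leq\lambda+\lambda^{1-p}M_n(x^p),$$
and this is obvious for $p=1$. If $p\geq2$, put $b_k=a_k^{2-p'}$, with $b\equiv1$ when $p=2$. Then $\|b\|_{W_{(p/2)'}}\leq1$. By \eqref{holder}, Kadison's inequality and the last display with exponent $p/2$,
$$(A_n^ax)^2\leq A_n^b(x^2)\leq\lambda^2+\lambda^{2-p}M_n(x^p).$$
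Apply \eqref{yeadon} to $x^p$ at level $\lambda^p$, and split general $x$ and $a$ into four positive parts. For $x\in L_p(\M)$ we obtain a projection $e$ such that
$$\tau(e^\perp)\leq C\lambda^{-p}\|x\|_p^p,\qquad\sup_n\|e(A_n^ax)e\|_\infty\leq C\lambda\|a\|_{W_{p'}}\quad\mbox{for all }a\in W_{p'}.$$
For $p\geq2$ the left factor $e$ can be dropped.

If $x_l\to x$, use this for $x-x_l$ with $\lambda=\|x-x_l\|_p^{1/2}$. If $a^{(l)}\to a$, use it for $x$ and $a-a^{(l)}$ with a large fixed $\lambda$. In both cases the criterion \eqref{cauchy}, or its bilateral form, passes to the limit.
\end{proof}

Regard $T$ as a contraction of the real Hilbert space $L_2^{sa}$, and put
$$\cH=\{x\in L_2^{sa}:\ T^{*m}T^mx=x=T^mT^{*m}x\mbox{ for all }m\geq1\}.$$
By \cite[Theorem I.3.2]{SF}, $\cH$ reduces $T$ and $T$ is unitary on it. Thus $T^t$ is defined on $\cH$ for all $t\in\Z$, with $T^{-1}=T^*$. Let $P$ be the orthogonal projection onto $\cH$; it commutes with $T$ and $T^*$. Set
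$$\J=\cH\cap L_1(\M)\cap\M.$$
The next lemma collects standard facts. For the Jordan structure in (b), compare \cite{ES}.

\begin{lemma}\label{jordan}
\begin{itemize}
\item[(a)] $P$ preserves positivity and does not increase the norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$. In particular, $\J$ is dense in $\cH$.
\item[(b)] If $y_1,y_2,y_3\in\J$, then $\re(y_1y_2)$ and $\re(y_1y_2y_3)$ lie in $\J$, and $T^t$ acts on them factor by factor. If $0\leq y\in\J$ and $K>0$, then $T^ty\geq0$ and $\tau(T^ty)=\tau(y)$. Moreover $y(K+y)^{-1}\in\J$, and $T^t$ maps it to $(T^ty)(K+T^ty)^{-1}$.
\item[(c)] For $x$ in a dense subspace of $\cH^\perp$ there is a constant $C_x$ such that $\|\sum_{k\geq0}\eta_kT^kx\|_2\leq C_x\|\eta\|_{\ell_2}$ for all finitely supported real $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $Q=\sum_{m\geq1}2^{-m-1}(T^{*m}T^m+T^mT^{*m})$ is a positive Dunford--Schwartz operator. On $L_2^{sa}$ it is positive semidefinite with fixed space $\cH$. So $Q^m\to P$ strongly, which gives (a).

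Let $y\in\J$. Then $y^2=(Qy)^2\leq Q(y^2)$ and $\tau(Q(y^2))\leq\tau(y^2)$. Hence $Q(y^2)=y^2$, that is, $y^2\in\J$. Likewise $(Ty)^2\leq T(y^2)$ and $\tau(T(y^2))\leq\|y\|_2^2=\tau((Ty)^2)$, so $T(y^2)=(Ty)^2$. By polarization, $T$ is an automorphism of $\J$ for the product $y_1\circ y_2=\re(y_1y_2)$. The claim on triple products follows from
$$\re(y_1y_2y_3)=(y_1\circ y_2)\circ y_3+(y_3\circ y_2)\circ y_1-(y_1\circ y_3)\circ y_2.$$
For $y\geq0$ we have $\tau(y)=\tau(T^*Ty)\leq\tau(Ty)\leq\tau(y)$. The last claim in (b) follows by approximating $(K+\cdot)^{-1}$ uniformly by polynomials on $[0,\|y\|_\infty]$.

For (c), let $\Delta=(1-TT^*)^{1/2}$. Telescoping gives $\sum_k\|\Delta T^{*k}y\|_2^2\leq\|y\|_2^2$. By duality, the inequality in (c) holds on the range of $\Delta$. Also, it holds for $x$ if and only if it holds for $Tx$. Since
$$1-T^mT^{*m}=\sum_{l<m}T^l\Delta^2T^{*l},\qquad T^m(1-T^{*m}T^m)=(1-T^mT^{*m})T^m,$$
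it holds on the ranges of $1-T^mT^{*m}$ and $1-T^{*m}T^m$. These ranges span a dense subspace of $\cH^\perp$.
\end{proof}

\section{The Cotlar type inequality}

This section contains the proof of Proposition \ref{cotlar}. Let $a\in W_2$ be real. Sequences are extended by zero to negative indices. For a pair $\pi=(n,n')$ of positive integers define functions on $\Z$ by
$$m_\pi=\tfrac1n\chi_{[0,n)}+\tfrac1{n'}\chi_{[0,n')},\qquad d_\pi=\tfrac1n\chi_{[0,n)}-\tfrac1{n'}\chi_{[0,n')},$$
and put
$$M_\pi=M_n+M_{n'}=\sum_tm_\pi(t)T^t,\qquad D_\pi=A_n^a-A_{n'}^a=\sum_td_\pi(t)a_tT^t.$$

We first isolate the scalar estimate. For $K\geq1$, let $X_K$ be the compact space of sequences $(\xi_s)_{s\geq0}$ in $[-K,K]$, and let $\theta$ be the left shift. Let $a^K\in X_K$ be the truncation $a^K_s=\max(-K,\min(a_s,K))$. Denote by $\mathcal I_K(a)$ the set of weak$^*$ cluster points of sequences $(\nu_j)_j$ in which $\nu_j$ is a convex combination of the measures
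$$\frac1n\sum_{t<n}\delta_{\theta^ta^K},\qquad n\geq j.$$
The function
$$\Omega_{L,R}(\xi)=\max_{\pi\in[L,R]^2}\Big|\sum_sd_\pi(s)a_s\xi_s\Big|$$
is continuous on $X_K$ and bounded by $2K\|a\|_{W_2}$.

\begin{lemma}\label{scalar}
If $a$ is classically good, then
\begin{equation}\label{test}
\lim_{L\to\infty}\sup_{R\geq L}\int\Omega_{L,R}\,d\nu=0\quad\mbox{for all large }K\mbox{ and all }\nu\in\mathcal I_K(a).
\end{equation}
\end{lemma}

\begin{proof}
Every $\nu\in\mathcal I_K(a)$ is a $\theta$-invariant probability measure. The hypothesis, applied to $(X_K,\nu,\theta)$ and $\varphi(\xi)=\xi_0$, says that $\sup_R\Omega_{L,R}\to0$ almost everywhere. Dominated convergence gives \eqref{test}.
\end{proof}

The proof below uses only $a\in W_2$ and \eqref{test}. We shall need this fact for Theorem \ref{main}(iii).

\begin{proof}[Proof of Proposition \ref{cotlar}]
We may assume $\|a\|_{W_2}\leq1$. By \eqref{holder} and Kadison's inequality,
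\begin{equation}\label{apriori}
(D_\pi y)^2\leq2M_\pi(y^2),\qquad y\in L_2^{sa}.
\end{equation}
Let $\mathcal G$ be the set of $x\in L_2^{sa}$ for which the conclusion holds for every $\delta>0$. By \eqref{elem} and \eqref{apriori}, $\mathcal G$ is a closed linear subspace.

\smallskip
\emph{Step 1: reduction to $\J$.}
Let $x$ be as in Lemma \ref{jordan}(c). For $l^2\leq n<(l+1)^2$, \eqref{elem} and \eqref{holder} give
$$(A_n^ax)^2\leq w_l:=2(A^a_{l^2}x)^2+\frac{2(2l+1)}{l^4}\sum_{l^2\leq k<(l+1)^2}a_k^2(T^kx)^2.$$
Since $a\in W_2$,
$$\sum_l\|w_l\|_1\leq2C_x^2\sum_ll^{-2}+C\|x\|_2^2\sum_{k\geq1}a_k^2k^{-3/2}<\infty.$$
So for large $L$ we may take $w=4\sum_{l\geq\lfloor\sqrt L\rfloor}w_l$ in \eqref{cot}. Hence $\cH^\perp\subset\mathcal G$, and it remains to show $\J\subset\mathcal G$.

Suppose that the conclusion fails for some $\delta>0$ and some $x\in\J$ with $\|x\|_2\leq1$. Then for every $j$ there is $R_j\geq j$ such that no $w$ satisfies the requirements with $L=j$ and $R=R_j$. Put $\Pi_j=[j,R_j]^2$, regard these index sets as disjoint, and write $z_\pi=D_\pi x\in\J$.

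\smallskip
\emph{Step 2: separation.}
Fix $j$. Let $\mathcal C$ be the set of families $(y_\pi)_{\pi\in\Pi_j}$ in $L_1^{sa}$ for which there is $w\geq0$ with $\|w\|_1\leq\delta$ and
$$y_\pi\leq\delta+w+M_\pi w\qquad\mbox{for all }\pi\in\Pi_j.$$
This set is convex and does not contain $(z_\pi^2)_\pi$. It is a neighbourhood of $0$, as one sees by taking $w=\sum_\pi|y_\pi|$. The Hahn--Banach theorem gives selfadjoint $h_\pi\in\M$ with
$$\sum_\pi\tau(h_\pi y_\pi)\leq\delta\leq\sum_\pi\tau(h_\pi z_\pi^2)\qquad\mbox{for all }(y_\pi)\in\mathcal C.$$
All negative families belong to $\mathcal C$, so $h_\pi\geq0$. Test with $y_\pi=\delta e$, where $e$ is a projection of finite trace, and then with $y_\pi=w+M_\pi w$. We obtain
\begin{equation}\label{dual}
\sum_\pi\tau(h_\pi)\leq1,\quad\sum_\pi h_\pi\leq1,\quad\sum_\pi M_\pi^*h_\pi\leq1,\quad\sum_\pi\tau(h_\pi z_\pi^2)\geq\delta,
\end{equation}
where the sums run over $\Pi_j$. By Lemma \ref{jordan}, $z_\pi^2\in\J$ and \eqref{dual} remains true for $Ph_\pi$. So we may assume $0\leq h_\pi\in\J$.

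Define positive semidefinite symmetric forms on $\cH$ by
$$B_j(y,y')=\sum_{\pi\in\Pi_j}\re\tau\big(h_\pi(D_\pi y)(D_\pi y')\big).$$
By \eqref{apriori} and \eqref{dual}, $B_j(y,y)\leq2\|y\|_2^2$. Moreover $B_j(x,y)=\tau(c_jy)$, where
$$c_j=\sum_{\pi\in\Pi_j}D_\pi^*\big(\re(z_\pi h_\pi)\big)\in\J.$$
Thus $\|c_j\|_2\leq2$. Fix a free ultrafilter $\U$ on the positive integers, and let $c\in\cH$ be the weak limit of $c_j$ along $\U$. Then $\tau(cx)\geq\delta$, so $c\neq0$. By the Cauchy--Schwarz inequality for $B_j$, the vector $c$ is orthogonal to the closed subspace
$$\mathcal Z=\{y\in\cH:\ B_i(y,y)\to0\mbox{ as }i\to\infty\}.$$
We shall reach a contradiction by proving that $c\in\mathcal Z$.

\smallskip
\emph{Step 3: the H\"older estimate.}
For $\pi\in\Pi_j$ and $t\in\Z$ put
$$v_{\pi,t}=(T^{-t}h_\pi)^{1/2},\qquad u_{\pi,t}=(T^{-t}z_\pi)v_{\pi,t},\qquad\gamma_\pi=\tau(h_\pi z_\pi^2)+\tau(h_\pi).$$
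By Lemma \ref{jordan}(b),
$$u_{\pi,t}u_{\pi,t}^*=T^{-t}(z_\pi h_\pi z_\pi),\qquad\|u_{\pi,t}\|_2^2=\tau(h_\pi z_\pi^2),\qquad\|v_{\pi,t}\|_2^2=\tau(h_\pi).$$
Also $\sum_\pi\tau(h_\pi z_\pi^2)=B_j(x,x)\leq2$, so $0<\sum_\pi\gamma_\pi\leq3$. For a family $\kappa=(\kappa_\pi)_{\pi\in\Pi_j}$ of finitely supported real functions on $\Z$, set
$$\Gamma_j(\kappa)=\sum_{\pi,t}\kappa_\pi(t)u_{\pi,t}v_{\pi,t}.$$
Since $\|u_{\pi,t}v_{\pi,t}\|_1\leq\gamma_\pi/2$, we have
\begin{equation}\label{L1}
\|\Gamma_j(\kappa)\|_1\leq2\max_\pi\|\kappa_\pi\|_{\ell_1}.
\end{equation}
For a real sequence $\xi$, we write $\Gamma_j[\xi]$ for $\Gamma_j(\kappa)$ with $\kappa_\pi(t)=d_\pi(t)\xi_t$. By Lemma \ref{jordan}(b), $c_j=\re\Gamma_j[a]$.

Suppose that $|\xi_t|\leq\psi(t)$ for $t\geq0$. We have $|d_\pi|\leq m_\pi$ and
$$\sum_{\pi,t}m_\pi(t)v_{\pi,t}^2=\sum_\pi M_\pi^*h_\pi\leq1.$$
So \eqref{holder}, applied to $\Gamma_j[\xi]^*$, yields
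\begin{equation}\label{row}
\Gamma_j[\xi]\Gamma_j[\xi]^*\leq\sum_{\pi,t}m_\pi(t)\psi(t)^2u_{\pi,t}u_{\pi,t}^*.
\end{equation}
Taking $\psi=|\xi|$ and the trace, we get
\begin{equation}\label{L2}
\|\Gamma_j[\xi]\|_2\leq2\|\xi\|_{W_2}.
\end{equation}

The estimate on the other side needs a cut-off. Fix $K\geq1$ large enough for \eqref{test}, and put
$$U_j=\sum_{\pi,t}m_\pi(t)u_{\pi,t}u_{\pi,t}^*\in\J,\qquad\phi_j=(1+U_j/K)^{-1}.$$
Then $\|U_j\|_1\leq4$ and $1-\phi_j\in\J$. By functional calculus,
\begin{equation}\label{cut}
0\leq\phi_j\leq1,\qquad\phi_jU_j\phi_j\leq K,\qquad\|1-\phi_j\|_2^2\leq4/K.
\end{equation}
Now \eqref{holder} gives
$$|\phi_j\Gamma_j[\xi]|^2\leq K\sum_{\pi,t}m_\pi(t)\psi(t)^2v_{\pi,t}^2.$$
Together with \eqref{row} and \eqref{elem}, this shows that
\begin{equation}\label{major}
\big(\re(\phi_j\Gamma_j[\xi])\big)^2\leq F_j(\psi),
\end{equation}
where
$$F_j(\psi)=\sum_{\pi,t}m_\pi(t)\psi(t)^2\big(Kv_{\pi,t}^2+\phi_ju_{\pi,t}u_{\pi,t}^*\phi_j\big).$$
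This majorant depends on $\xi$ only through $\psi$. Its trace involves only a mean of $\psi^2$:
\begin{equation}\label{trace}
\|F_j(\psi)\|_1\leq K\sum_{\pi\in\Pi_j}\gamma_\pi\sum_tm_\pi(t)\psi(t)^2.
\end{equation}

\smallskip
\emph{Step 4: approximation of $c$.}
Put $b=a^K$ and $c_{j,K}=\re(\phi_j\Gamma_j[b])$. By Lemma \ref{jordan}(b), $c_{j,K}\in\J$, and by \eqref{L2}, $\|c_{j,K}\|_2\leq2$. Since $|a_t-b_t|\leq a_t^2/K$, the estimates \eqref{L1}, \eqref{L2} and \eqref{cut} give
$$\|c_j-c_{j,K}\|_1\leq\|\Gamma_j[a-b]\|_1+\|1-\phi_j\|_2\|\Gamma_j[b]\|_2\leq8K^{-1/2}.$$
Let $c^K\in\cH$ be the weak limit of $c_{j,K}$ along $\U$. Then $\|c^K\|_2\leq2$, and $|\tau((c-c^K)y)|\leq8K^{-1/2}\|y\|_\infty$ for $y\in\J$. Hence $c^K\to c$ weakly as $K\to\infty$. As $\mathcal Z$ is weakly closed, it suffices to prove that $c^K\in\mathcal Z$.

\smallskip
\emph{Step 5: composition of the two scales.}
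Fix an integer $s\geq0$ and put $\phi_{j,s}=(1+T^sU_j/K)^{-1}$. By Lemma \ref{jordan}(b),
$$T^sc_{j,K}=\re\big(\phi_{j,s}\Gamma_j(\kappa^s)\big),\qquad\kappa^s_\pi(t)=d_\pi(t+s)b_{t+s}.$$
For $\pi\in\Pi_j$, translation by $s$ changes each of $d_\pi$ and $m_\pi$ by at most $4s/j$ in $\ell_1(\Z)$. Thus \eqref{L1} gives
$$\|\Gamma_j(\kappa^s)-\Gamma_j[\theta^sb]\|_1\leq8Ks/j.$$
Moreover, by $\|\phi_{j,s}-\phi_j\|_\infty\leq1$ and the resolvent identity,
$$\|\phi_{j,s}-\phi_j\|_2^2\leq\|\phi_{j,s}-\phi_j\|_1\leq\|T^sU_j-U_j\|_1\leq8s/j.$$
Since $\|\Gamma_j[\theta^sb]\|_2\leq2K$, we conclude that
\begin{equation}\label{shift}
\big\|T^sc_{j,K}-\re(\phi_j\Gamma_j[\theta^sb])\big\|_1\to0\qquad\mbox{as }j\to\infty.
\end{equation}

Now fix $i$. For $\rho\in\Pi_i$ and $t\geq0$ define
$$I_\rho(t)=\sum_sd_\rho(s)a_sb_{s+t},\qquad Y_{\rho,j}=\re(\phi_j\Gamma_j[I_\rho]).$$
By \eqref{shift}, $\|D_\rho c_{j,K}-Y_{\rho,j}\|_1\to0$ as $j\to\infty$. Both terms are bounded in $L_2(\M)$. Hence $Y_{\rho,j}\to D_\rho c^K$ weakly in $L_2(\M)$ along $\U$.

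For every $\rho\in\Pi_i$ we have $|I_\rho(t)|\leq\psi_i(t):=\Omega_{i,R_i}(\theta^tb)$. So \eqref{major} gives $Y_{\rho,j}^2\leq F_j(\psi_i)$ for all $\rho\in\Pi_i$. A bounded positive quadratic form is weakly lower semicontinuous, and $\sum_{\rho\in\Pi_i}h_\rho\leq1$. Therefore
\begin{equation}\label{lsc}
B_i(c^K,c^K)\leq\lim_{j\to\U}\sum_{\rho\in\Pi_i}\tau(h_\rho Y_{\rho,j}^2)\leq\lim_{j\to\U}\|F_j(\psi_i)\|_1.
\end{equation}
Consider the probability measures
$$\nu_j=\Big(2\sum_{\pi\in\Pi_j}\gamma_\pi\Big)^{-1}\sum_{\pi\in\Pi_j}\gamma_\pi\sum_tm_\pi(t)\delta_{\theta^tb}$$
on $X_K$. Their weak$^*$ limit $\nu$ along $\U$ belongs to $\mathcal I_K(a)$ and does not depend on $i$. By \eqref{lsc} and \eqref{trace},
$$B_i(c^K,c^K)\leq6K\int\Omega_{i,R_i}^2\,d\nu\leq12K^2\int\Omega_{i,R_i}\,d\nu.$$
By \eqref{test}, the right side tends to $0$ as $i\to\infty$. Thus $c^K\in\mathcal Z$ for all large $K$, and so $c\in\mathcal Z$. This contradicts $0\neq c\perp\mathcal Z$.
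\end{proof}

\section{Proof of Theorem \ref{main}}

We prove (ii) first, since (i) is deduced from it.

\begin{proof}[Proof of Theorem \ref{main} (ii) and (i)]
A $q$-universal weight is classically good: take $\M=L_\infty(X)$ and $T\varphi=\varphi\circ\theta$. For the converse, note that the real and imaginary parts of a classically good weight are classically good, as one sees by testing on real functions. By Lemma \ref{scalar}, it is enough to show that
\begin{equation}\label{claim}
\mbox{for $q\geq2$, every real $a\in W_q$ satisfying \eqref{test} is $q$-universal.}
\end{equation}

Let $x\in L_2^{sa}$ and $0<\delta<1$, and take $L$ as in Proposition \ref{cotlar}. For $R\geq L$, apply \eqref{yeadon} at level $\delta^{1/2}$ to the corresponding $w$. By \eqref{cot}, we get a projection $e_R$ with
$$\tau(e_R^\perp)\leq C\delta^{1/2},\qquad\|(D_\pi x)e_R\|_\infty\leq2\delta^{1/4}\quad\mbox{for }\pi\in[L,R]^2.$$
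Let $r$ be a weak$^*$ cluster point of $(e_R)_R$. Then $0\leq r\leq1$, and $\tau(1-r)\leq C\delta^{1/2}$ by lower semicontinuity. Pairing with elements of $L_1(\M)\cap L_2(\M)$ shows that $\|(D_\pi x)r\|_\infty\leq2\delta^{1/4}$ for all $\pi\in[L,\infty)^2$. So the projection $e=\chi_{[1/2,1]}(r)$ satisfies
$$\tau(e^\perp)\leq2C\delta^{1/2},\qquad\sup_{n,n'\geq L}\|(A_n^ax-A_{n'}^ax)e\|_\infty\leq4\delta^{1/4}.$$
By \eqref{cauchy} and linearity, $(A_n^ax)_n$ converges a.u.\ for all $x\in L_2(\M)$. If $q'\leq p<\infty$, then $a\in W_{p'}$ and $L_2(\M)\cap L_p(\M)$ is dense in $L_p(\M)$. Lemma \ref{closed} now gives \eqref{claim}, and hence (ii).

Lemma \ref{closed} also shows that, for $1<q<\infty$,
\begin{equation}\label{limit}
\mbox{a $W_q$-limit of bounded $\infty$-universal weights is $q$-universal.}
\end{equation}

For $q=\infty$, part (i) follows from (ii) and Bourgain's theorem. For $q<\infty$, put $g_l=g\chi_{\{|g|\leq l\}}$. For almost every $\eta$, all the weights $(g_l(S^k\eta))_k$ are $\infty$-universal. The functions
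$$\eta\mapsto\sup_n\frac1n\sum_{k<n}|g-g_l|^q(S^k\eta)$$
decrease with $l$ and tend to $0$ in measure, by the maximal ergodic theorem. So they tend to $0$ almost everywhere, and \eqref{limit} gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Apart from the bound on $\sigma(f^\perp)$, the required properties pass from $f$ to its subprojections. We may therefore intersect countably many projections, and assume $y\geq0$. We regard a state $\omega$ of $f\cN f$ as the state $\omega(f\cdot f)$ of $\cN$.

Suppose first that $y$ is bounded. By (ii) with $a\equiv1$, applied to $\beta\otimes\beta$, the bounded sequence
$$Z_n=\frac1n\sum_{k<n}\beta^ky\otimes\beta^ky$$
converges a.u.\ in $\cN\overline\otimes\cN$. For a selfadjoint $z$ and a projection $e$ we have $\pm z\leq2\|ze\|_\infty+\|z\|_\infty e^\perp$. Since the trace is finite, there are integers $L_l$ and positive $G_l\in\cN\overline\otimes\cN$ such that
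\begin{equation}\label{Gl}
\|G_l\|_1\leq4^{-l}\qquad\mbox{and}\qquad Z_n-Z_{n'}\leq G_l\quad\mbox{for }n,n'\geq L_l.
\end{equation}
Put $h=\sum_{l\geq1}2^l(\id\otimes\sigma)(G_l)\in L_1(\cN)$.

Let $\mathcal A$ be the separable unital $C^*$-algebra generated by the $\beta^ky$. For $v\in\mathcal A$, the averages $\frac1n\sum_{t<n}\beta^tv$ converge a.u. By the mean ergodic theorem and the hypothesis on $\beta$, the limit is $\sigma(v)$. Using a countable dense subset of $\mathcal A$ and a spectral projection of $h$, we find $f$ with $\sigma(f^\perp)<\varepsilon$ such that $\Lambda=\|fhf\|_\infty<\infty$ and
\begin{equation}\label{generic}
\frac1n\sum_{t<n}\omega(\beta^tv)\to\sigma(v)\qquad\mbox{for all }v\in\mathcal A
\end{equation}
and all states $\omega$ of $f\cN f$.

Fix such a state and put $a_k=\omega(\beta^ky)$. We verify \eqref{test} for $K\geq\|y\|_\infty$, in which case $a^K=a$. Let $R\geq L\geq L_l$. For $\pi\in[L,R]^2$ set $y_\pi=\sum_sd_\pi(s)a_s\beta^sy\in\mathcal A$. Exchanging the two entries of $\pi$ changes the sign of $y_\pi$, so
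$$\Omega_{L,R}(\theta^ta)=\max_\pi\omega(\beta^ty_\pi).$$
Let $\pi(t)$ attain this maximum. Choose a sequence of integers $N$ along which $\frac1N\sum_{t<N}\Omega_{L,R}(\theta^ta)$ tends to its upper limit and each of the positive functionals
$$\frac1N\sum_{t<N,\ \pi(t)=\pi}\omega\circ\beta^t$$
has a weak$^*$ limit $\varphi_\pi$ on $\mathcal A$. By \eqref{generic}, $\sum_\pi\varphi_\pi=\sigma$ on $\mathcal A$. By the Radon--Nikodym theorem for traces, $\varphi_\pi=\sigma(r_\pi\,\cdot)$ for positive elements $r_\pi$ of the weak closure of $\mathcal A$ with $\sum_\pi r_\pi=1$.

The slice maps $E_\pi=\id\otimes\sigma(r_\pi\,\cdot)$ are positive and add up to $\id\otimes\sigma$. Hence \eqref{Gl} gives
\begin{align*}
\limsup_{N\to\infty}\frac1N\sum_{t<N}\Omega_{L,R}(\theta^ta)&=\sum_\pi\sigma(r_\pi y_\pi)=\sum_{\pi=(n,n')}\omega\big(E_\pi(Z_n-Z_{n'})\big)\\
&\leq\omega\big((\id\otimes\sigma)(G_l)\big)\leq2^{-l}\Lambda.
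\end{align*}
It follows that $\int\Omega_{L,R}\,d\nu\leq2^{-l}\Lambda$ for every $\nu\in\mathcal I_K(a)$. So \eqref{test} holds, and $a$ is $\infty$-universal by \eqref{claim}.

Finally let $q<\infty$ and $0\leq y\in L_q(\cN)$. Choose bounded spectral truncations $0\leq y_l\leq y$ with $\|y-y_l\|_q^q\leq4^{-l}$, and put
$$h'=y^q+\sum_{l\geq1}2^l(y-y_l)^q\in L_1(\cN).$$
By the bounded case and \eqref{yeadon}, there are $\Lambda'<\infty$ and a projection $f$ with $\sigma(f^\perp)<\varepsilon$ that works for every $y_l$ and satisfies
$$\frac1n\sum_{k<n}f\beta^k(h')f\leq\Lambda'\qquad\mbox{for all }n.$$
Since $y\leq1+h'$, each $f\beta^k(y)f$ is bounded. Given a state $\omega$ of $f\cN f$, let $a$ and $a^{(l)}$ be the weights attached to $y$ and $y_l$, and put $\alpha=a_k-a_k^{(l)}\geq0$. By convexity,
$$(y-y_l)^q\geq\alpha^q+q\alpha^{q-1}(y-y_l-\alpha).$$
Applying $\omega(f\beta^k(\cdot)f)$, we get $|a_k-a_k^{(l)}|^q\leq\omega\big(f\beta^k((y-y_l)^q)f\big)$. Thus $\|a-a^{(l)}\|_{W_q}^q\leq2^{-l}\Lambda'$, and $a$ is $q$-universal by \eqref{limit}.
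\end{proof}

\begin{remark}
The approximation by bounded weights in (i) and (iii) is also valid in $W_1$ when $q=1$. Since $\|A_n^ax\|_\infty\leq\|a\|_{W_1}\|x\|_\infty$, the resulting weights give a.u.\ convergence for every $x\in L_2(\M)\cap\M$. For finite traces this is the remaining endpoint $(p,q)=(\infty,1)$ of the H\"older range.
\end{remark}

\end{document}
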